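# The semiclassical limit for Bloch electrons without a gap condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the semiclassical model of solid state physics with no assumption on the band structure. The dimension is arbitrary, the periodic potential may have Coulomb singularities, all bands may be populated, and the bands may cross in any way. The classical flow is defined almost everywhere on a desingularized Bloch variety. We prove that Gaussian beam superpositions along this flow approximate the wave function in $L^2$, and that the flow transports the limiting phase-space densities. We also derive the multi-band Vlasov–Poisson system from the Schrödinger–Poisson system in an arbitrary three-dimensional crystal.

## 1. Introduction

An electron in a crystal with slowly varying external fields is described by
$$
i\varepsilon\partial_t\psi=H^\varepsilon\psi,\qquad H^\varepsilon=\tfrac12(\varepsilon D-A(x))^2+V(x/\varepsilon)+U(x),\qquad D=-i\nabla,
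$$
where $V$ is periodic. The semiclassical model asserts that, as $\varepsilon\to0$, an electron in a band $E(k)$ moves according to
$$
\dot q=\nabla E(k),\qquad \dot k=-\nabla U(q)+B(q)\dot q,\qquad B_{ln}=\partial_lA_n-\partial_nA_l. \tag{1}
$$

**Previous results.** Liu and Pryporov [LP], building on [DGR], give an $O(\varepsilon^{1/2})$ error bound for Gaussian beam superpositions. They assume that $V\in C^2$, that all bands are strictly separated, and that the data occupy finitely many bands. They leave infinitely many bands and Coulomb singularities open.

The strongest general results with external fields also need isolated bands.

- Hövermann, Spohn and Teufel [HST] and Panati, Spohn and Teufel [PST] prove Egorov theorems for isolated bands. They allow singular $V$, and [PST] includes magnetic fields.
- Carles and Sparber [CS] treat wave packets in a simple band. Delgadillo, Lu and Yang [DLY] obtain an $O(\varepsilon)$ frozen Gaussian approximation for finitely many isolated bands.
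- Bechouche, Mauser and Poupaud [BMP] derive the Vlasov–Poisson system for data concentrated in isolated bands.

Without external fields the bands decouple exactly; see [GMMP]. Crossings of prescribed types have been analysed in detail: conical crossings in [Ha, FG], a one-dimensional Bloch crossing in [WW], and smooth codimension-one crossings in [FLR]. The paper [CFM] treats crossings in the effective mass scaling. These works impose hypotheses on the crossings which a given crystal need not satisfy. I know of no earlier derivation of (1) for an arbitrary band structure.

**What is new.** We make no hypothesis on the bands, and prove the following.

1. Equation (1) defines a canonical global flow for almost every initial condition (Theorem 1).
2. Gaussian beam superpositions follow this flow through crossings, with an explicit local rate (Theorem 2).
3. For WKB data occupying all bands, the superpositions converge in $L^2$. This holds for every phase if $d=1$, and for almost every momentum shift of every phase if $d\ge2$ (Theorem 3).
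4. The flow transports phase-space densities. For fermionic states with bounded second moments, no genericity condition is needed (Theorem 4).
5. The Vlasov–Poisson limit holds in every crystal (Theorem 5).

**Borrowed ideas.** The analytic structure of the bands goes back to Wilcox [Wi]. Lemma 6 is a codimension-one form of the multiparameter Rellich theorems of [KP, PR]; we give a direct proof. That volume-preserving flows avoid small sets is Aizenman's principle [Ai]. Semiclassical limits for almost all data appear in [AFFGP], and the use of mixed states follows [LiP]. The regularized correctors come from adiabatic theory [BF, AE], and the windowed Bloch transform from [DLY].

## 2. Results

Let $\Gamma\subset\mathbb R^d$ be a lattice, $\Gamma^*$ its dual, and $Y^*$ a fundamental parallelepiped of $\Gamma^*$. Give $\mathbb T=\mathbb R^d/\Gamma$ its normalized measure, and put $\mathcal H=L^2(\mathbb T)$ and $\mathcal D=H^2(\mathbb T)$. Throughout, $0<\varepsilon\le1$, the potentials are real, and we assume only:

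- $V\in L^2(\mathbb T)$ if $d\le3$, and $V\in L^r(\mathbb T)$ for some $r>d/2$ if $d\ge4$.
- $A$ and $U$ are smooth, $\partial^\alpha A$ is bounded for $|\alpha|\ge1$, and $\partial^\alpha U$ is bounded for $|\alpha|\ge2$.

This allows Coulomb singularities in $d=3$, and constant electric and magnetic fields. The operator $H^\varepsilon$ is essentially self-adjoint on $C_c^\infty$ [LS]. Write $\mathcal U(t)=e^{-itH^\varepsilon/\varepsilon}$.

Set $v=D_y+k$ and $H(k)=\frac12v^2+V(y)$. This is an analytic family with domain $\mathcal D$ and compact resolvent, and $H(k+\gamma)=e^{-i\gamma\cdot y}H(k)e^{i\gamma\cdot y}$ for $\gamma\in\Gamma^*$. Since $V$ is infinitesimally bounded relative to the Laplacian, we have, uniformly in $k$,
$$
\tfrac14\|vu\|^2-C\|u\|^2\le\langle u,H(k)u\rangle\le\|vu\|^2+C\|u\|^2. \tag{2}
$$

### 2.1. The classical flow

Let $\Sigma=\{(k,\lambda):\lambda\in\operatorname{spec}H(k)\}$ be the Bloch variety.

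**Definition.** A point $(k_0,\lambda_0)\in\Sigma$ is *tame* if it has a connected open neighbourhood $O\times I$ with the following properties.

- There are analytic functions $E_1,\dots,E_J:O\to I$ with $E_j(k_0)=\lambda_0$, and analytic, nonzero, mutually orthogonal projections $P_j(k)$, such that $\mathbf 1_I(H(k))=\sum_jP_j(k)$ and $HP_j=E_jP_j$.
- If $J\ge2$, there is an analytic $\sigma$ with $\sigma(k_0)=0$ and $d\sigma\ne0$ such that, for $i\neq j$, the difference $E_i-E_j$ is $\sigma^{m_{ij}}$ times a nowhere vanishing analytic function.

Let $\mathcal B$ be the set of germs of the pairs $(E_j,P_j)$ at tame points. By the identity theorem, these germs do not depend on the choices made. All points of $\Sigma\cap(O\times I)$ are tame, and the part of $\mathcal B$ above them consists of $J$ disjoint copies of $O$, called *sheets*. With the sheets as charts, $\mathcal B$ is a second countable Hausdorff analytic manifold.

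A point $\beta\in\mathcal B$ has a quasimomentum $k$, an energy $E$ and a projection $P$. The projection is smooth with values in the bounded operators $\mathcal H\to\mathcal D$, because $P=(E+i)(H+i)^{-1}P$.

The germs at points with $J\ge2$ form a closed hypersurface $\mathcal W\subset\mathcal B$, locally $\{\sigma=0\}$, called the *wall*. The *order* of a wall point is $\max_{i\ne j}m_{ij}$.

Phase space is $X=\mathbb R^d\times\mathcal B$, with points $z=(q,\beta)$ and measure $dz=dq\,dk$ on each sheet. Equation (1) defines a smooth divergence-free vector field on $X$, with local flow $\Phi_t$. Let $\Omega_T$ be the set of points whose orbit exists on $[0,T]$ and is never tangent to $\mathbb R^d\times\mathcal W$ during that time.

**Theorem 1.** *For every $T>0$, the set $\Omega_T$ is open and $X\setminus\Omega_T$ has measure zero. If $d=1$, every point of $\Sigma$ is tame and every orbit is global.*

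At a wall an orbit keeps its analytic sheet, so its band number in increasing order may change. The case $V=0$, with sheets $\frac12|k+\gamma|^2$, shows that this is necessary.

### 2.2. Gaussian beams

Let $\mathcal S=\mathcal S(\mathbb R^d_\xi;\mathcal H)$. For $\phi\in\mathcal S$ and $p=k+A(q)$, define
$$
(W_{q,k}\phi)(x)=\varepsilon^{-d/4}e^{ip\cdot(x-q)/\varepsilon}\,\phi\Big(\frac{x-q}{\sqrt\varepsilon},\frac x\varepsilon\Big).
$$
Along an orbit $\Phi_tz$, put
$$
\eta=D_\xi-(\xi\cdot\nabla)A(q),\qquad A_2=\tfrac12(\xi\cdot\nabla)^2A(q),\qquad U_2=\tfrac12(\xi\cdot\nabla)^2U(q),
$$
$$
Q=\tfrac12\sum_{l,n}(\partial_l\partial_nE)\,\eta_l\eta_n-A_2\cdot\nabla E+U_2,\qquad
\mathcal M=\frac i2\sum_{l,n}B_{ln}\,P(\partial_lP)(H-E)(\partial_nP)P.
$$
Given $\phi_0=P(\beta)\phi_0\in\mathcal S$, solve
$$
i\partial_t\phi=\big(Q-\mathcal M+i[\dot P,P]\big)\phi,\qquad\phi(0)=\phi_0, \tag{3}
$$
and define the *beam*
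$$
G_z(t)\phi_0=e^{iS(t)/\varepsilon}W_{q(t),k(t)}\phi(t),\qquad S(t)=\int_0^t\big(p\cdot\dot q-E-U(q)\big)\,ds.
$$

The propagator of (3) is a tensor product. One factor is the propagator of the quadratic operator $Q$, which preserves Schwartz functions and Gaussians. The other is a unitary on $\mathcal H$ carrying $\operatorname{Ran}P(0)$ to $\operatorname{Ran}P(t)$. Gaussian beams correspond to $\phi_0=g_M\otimes u$, where $M$ is real symmetric and
$$
g_M(\xi)=\pi^{-d/4}e^{(i\xi\cdot M\xi-|\xi|^2)/2}.
$$

Call a measure $\nu$ on $X$ *admissible* if $\nu\{z:(q,k)\in\mathsf B\}\le1$ for every ball $\mathsf B\subset\mathbb R^{2d}$ of radius $\sqrt\varepsilon$. Up to constants, this covers single beams, discrete sums, integrals over a Lagrangian graph, and integrals over phase space.

**Theorem 2.** *Let $K\subset\Omega_T$ be compact and $\mathcal F\subset\mathcal S$ bounded. Let $m$ be the largest order of a wall point met by orbits from $K$ during $[0,T]$, with $m=1$ if there is none. There is a constant $C$ with the following property. For every $\varepsilon$, every admissible $\nu$ on $K$, every $c\in L^2(\nu)$ and every measurable family $\phi_z=P(\beta)\phi_z\in\mathcal F$, the superposition*
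$$
\Psi(t)=\int_Kc(z)\,G_z(t)\phi_z\,d\nu(z)
$$
*satisfies*
$$
\sup_{0\le t\le T}\|\mathcal U(t)\Psi(0)-\Psi(t)\|_{L^2}\le C\varepsilon^{1/(m+1)}\|c\|_{L^2(\nu)}. \tag{4}
$$
*If $d=1$, then (4) holds for every compact $K\subset X$, with exponent $1/(2m+2)$.*

The exponent $1/(m+1)$ is the Born–Fock exponent [BF]. For $m=1$ it cannot be improved, since a crossing excites a second packet of size $\varepsilon^{1/2}$ [WW].

*When $d=1$, one may replace $\Omega_T$ by $X$ in everything below, provided the exponent is halved.*

### 2.3. Wave functions

Define $\mathsf W_{q,k}:\mathcal H\to L^2(\mathbb R^d)$ by $\mathsf W_{q,k}u=W_{q,k}(g_0\otimes u)$. Identify $\bar X=X/\Gamma^*$ with $\{z\in X:k\in Y^*\}$. For $\psi\in L^2$, set
$$
c_\psi(z)=P(\beta)\mathsf W_{q,k}^*\psi,\qquad d\nu_\varepsilon=(2\pi\varepsilon)^{-d}dz,\qquad d\mu_\psi^\varepsilon=\|c_\psi\|^2d\nu_\varepsilon .
$$
We show in Section 6 that $\mu_\psi^\varepsilon(\bar X)=\|\psi\|^2$.

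For a real $S_0\in C^\infty(\mathbb R^d)$, put $k_0(x)=\nabla S_0(x)-A(x)$. Let $\Lambda=\{(x,\beta)\in X:k=k_0(x)\}$, with measure $dx$ on each sheet. Call $S_0$ *regular* if, for almost every $x$, all points of $\Sigma$ above $k_0(x)$ are tame and all points of $\Lambda$ above $x$ lie in $\bigcap_T\Omega_T$.

**Theorem 3.** *The following estimates hold uniformly for $0\le t\le T$, with $m$ as in Theorem 2.*

*(a) Let $K\subset\bar X$ be a Borel set with compact closure in $\Omega_T$. For every $\psi\in L^2$,*
$$
\Big\|\mathcal U(t)\psi-\int_KG_z(t)(g_0\otimes c_\psi(z))\,d\nu_\varepsilon\Big\|\le C_K\varepsilon^{1/(m+1)}\|\psi\|+\mu_\psi^\varepsilon(\bar X\setminus K)^{1/2}.
$$

*(b) Let $\psi_0=a(x,x/\varepsilon)e^{iS_0(x)/\varepsilon}$ with $a\in C_c^\infty(\mathbb R^d;\mathcal H)$. For compact $K\subset\Lambda\cap\Omega_T$, set*
$$
\Psi_K(t)=(4\pi\varepsilon)^{-d/4}\int_Ke^{iS_0(x)/\varepsilon}\,G_{(x,\beta)}(t)\big(g_{\nabla^2S_0(x)}\otimes P(\beta)a(x)\big)\,dx
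$$
*and $a_K(x)=\sum_{\beta:(x,\beta)\in K}P(\beta)a(x)$. Then*
$$
\|\mathcal U(t)\psi_0-\Psi_K(t)\|\le C_K\varepsilon^{1/(m+1)}+C_0\|a-a_K\|_{L^2(\mathbb R^d\times\mathbb T)},
$$
*where $C_0$ is independent of $K$ and $\varepsilon$.*

*(c) If $S_0$ is regular, there are compact sets $K_\varepsilon$ with $\sup_{t\le T}\|\mathcal U(t)\psi_0-\Psi_{K_\varepsilon}(t)\|\to0$. For every $S_0$, the phase $S_0(x)+\zeta\cdot x$ is regular for almost every $\zeta\in\mathbb R^d$. If $d=1$, or if all bands are separated, the convergence holds for every $S_0$.*

For finitely many isolated bands one can take $a_K=a$ and $m=1$. This gives the rate of [LP] for Coulomb potentials. Part (c) gives convergence with infinitely many bands.

### 2.4. Densities

For a density matrix $\varrho\ge0$ with $\operatorname{tr}\varrho=1$, set
$$
F^\varepsilon(q,k)=(2\pi\varepsilon)^{-d}\mathsf W_{q,k}^*\varrho\mathsf W_{q,k},\qquad f^\varepsilon(z)=\operatorname{tr}\big(P(\beta)F^\varepsilon(q,k)\big).
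$$
Then $f^\varepsilon$ is a probability density on $\bar X$. Its $q$-marginal is the position density $\varrho(x,x)$ convolved with a Gaussian of width $\sqrt\varepsilon$. We use the condition
$$
\varrho^\varepsilon\le C\varepsilon^d,\qquad \operatorname{tr}\big((|x|^2-\varepsilon^2\Delta)\varrho^\varepsilon\big)\le C. \tag{F}
$$
The first bound is the Pauli principle for about $\varepsilon^{-d}$ electrons.

**Theorem 4.** *Let $f^\varepsilon(t)$ be the density of $\mathcal U(t)\varrho^\varepsilon\mathcal U(t)^*$.*

*(a) Suppose that $f^\varepsilon(0)\,dz\to\mu_0$ narrowly on $\bar X$, and that $\mu_0$ is concentrated on $\Omega_T$. Then $f^\varepsilon(t)\,dz\to(\Phi_t)_*\mu_0$ narrowly for $0\le t\le T$.*

*(b) Under (F), the family $f^\varepsilon(0)$ is weakly relatively compact in $L^1(\bar X)$. Every limit satisfies the hypothesis of (a) for all $T$.*

Finally let $d=3$, $A=0$ and $H_{\rm per}=-\frac{\varepsilon^2}2\Delta+V(x/\varepsilon)$. Fix a real background charge $n_D\in L^1\cap L^\infty$. The Schrödinger–Poisson system is
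$$
i\varepsilon\partial_t\varrho^\varepsilon=[H_{\rm per}+U^\varepsilon,\varrho^\varepsilon],\qquad U^\varepsilon=\frac1{4\pi|x|}*(n^\varepsilon-n_D),\qquad n^\varepsilon(x)=\varrho^\varepsilon(x,x). \tag{5}
$$
We consider the usual finite-energy solutions. The eigenvalues of $\varrho^\varepsilon$ are constant, its eigenfunctions solve the Schrödinger equation in $C(\mathbb R;H^1)$, and the energy $\operatorname{tr}(H_{\rm per}\varrho^\varepsilon)+\frac12\|\nabla U^\varepsilon\|_2^2$ is conserved.

**Theorem 5.** *Let the initial data of (5) satisfy (F). Every sequence $\varepsilon\to0$ has a subsequence along which, for all $t\ge0$, $f^\varepsilon(t)\rightharpoonup f(t)$ in $L^1(\bar X)$ and $\nabla U^\varepsilon(t)\to\nabla U(t)$ in $L^2$. The limit is a weak solution of*
$$
\partial_tf+\nabla E\cdot\nabla_qf-\nabla U\cdot\nabla_kf=0,\qquad U=\frac1{4\pi|x|}*\Big(\int_{\mathcal B/\Gamma^*}f\,dk-n_D\Big). \tag{6}
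$$
*The weak formulation holds for every bounded $C^1$ function on $[0,\infty)\times\bar X$ that has bounded derivatives and vanishes for large $t+|q|+E$. Test functions need not vanish near any crossing.*

**Limits of the results.** For $d\ge2$ some exceptional data are unavoidable. In a honeycomb potential, WKB data sitting at a Dirac point follow a Dirac equation rather than rays [FW]. We claim no rate in Theorem 3(c), and no uniqueness for (6).

## 3. Proof of Theorem 1

Differentiating $(H-E)P=0$ once and twice on a sheet gives
$$
(H-E)\nabla P=(\nabla E-v)P,\qquad\text{hence}\quad PvP=(\nabla E)P, \tag{7}
$$
$$
(\partial_lE-v_l)\partial_nP+(\partial_nE-v_n)\partial_lP=(\delta_{ln}-\partial_l\partial_nE)P+(H-E)\partial_l\partial_nP. \tag{8}
$$

Let $Z\subset\mathbb R^d$ be the projection of the set of non-tame points.

**Lemma 6.** *The set $Z$ is contained in countably many submanifolds of dimension $d-2$. It is empty if $d=1$.*

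*Proof.* The statement is local on $\Sigma$. By analytic perturbation theory [Ka], near a given point we may replace $H(k)$ by an analytic Hermitian matrix $N(k)$ on a ball. Extend $N$ holomorphically, and list its eigenvalues $\lambda_1,\dots,\lambda_r$ with multiplicity. The symmetric functions
$$
\mathsf D_j=\sum_{L\subset\{1,\dots,r\},\ |L|=j}\ \prod_{l<n,\ l,n\in L}(\lambda_l-\lambda_n)^2
$$
are holomorphic in $k$. If there are exactly $j$ distinct eigenvalues $\mu_l$, with multiplicities $r_l$, then
$$
\mathsf D_j=r_1\cdots r_j\prod_{l<n}(\mu_l-\mu_n)^2\ne0,\qquad \mathsf D_{j'}=0\quad\text{for }j'>j. \tag{9}
$$

Let $J$ be the largest number of distinct eigenvalues for real $k$, and put $\mathsf D=\mathsf D_J$. The functions $\mathsf D_j$ with $j>J$ vanish identically. Hence for complex $k$ too there are at most $J$ distinct eigenvalues, with equality exactly where $\mathsf D\ne0$. Near such a point no eigenvalue can split, so the eigenvalues and eigenprojections are holomorphic. Real points of this kind are not in $Z$.

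*Zeros at which $\mathsf D$ is a power of a coordinate.* Suppose that near a real zero $\mathsf D$ is $\sigma^\ell$ times a nonvanishing function, with $\sigma$ real analytic and $d\sigma\ne0$. Use real analytic coordinates $(\sigma,k')$ centred there.

On a small polydisc minus $\{\sigma=0\}$, the $J$ eigenvalues are bounded and locally holomorphic. After the substitution $\sigma=\zeta^n$ with $n=J!$, they are single-valued and extend across $\zeta=0$:
$$
\mu_j=\sum_{l\ge0}c_{jl}(k')\zeta^l .
$$
For real $k'$, both $\zeta\in\mathbb R$ and $\zeta\in e^{i\pi/n}\mathbb R$ give real $k$, hence real eigenvalues. So $c_{jl}$ and $e^{i\pi l/n}c_{jl}$ are both real, and $c_{jl}=0$ unless $n$ divides $l$. Thus $\mu_j$ is holomorphic in $k$.

By (9), each difference $\mu_i-\mu_j$ divides $\sigma^\ell$. It is therefore a power of $\sigma$ times a nonvanishing function. Consequently the projection
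$$
\prod_{i\ne j}\frac{N-\mu_i}{\mu_j-\mu_i}
$$
has at worst a pole along $\sigma=0$. It has norm one at real points with $\sigma\ne0$. Its negative Laurent coefficients thus vanish for real $k'$, and so vanish identically. Grouping the $\mu_j$ by their value at the centre shows that all points above the centre are tame.

*The remaining zeros.* Let $h$ be a nonzero analytic function on a connected manifold. In local coordinates, each zero of $h$ lies on one of the countably many hypersurfaces $\{\partial^\alpha h=0,\ d\partial^\alpha h\ne0\}$.

Let $k_1$ be a zero of $\mathsf D$ of exact order $\ell$. It lies on a component $\mathsf S$ of such a hypersurface for $h=\mathsf D$. If all derivatives of $\mathsf D$ of order less than $\ell$ vanish on $\mathsf S$, we are in the previous case, with $\sigma$ a defining function of $\mathsf S$. Otherwise $k_1$ is a zero of some restriction $\partial^\alpha\mathsf D|_{\mathsf S}\not\equiv0$, which is impossible if $d=1$. There are countably many pairs $(\mathsf S,\alpha)$, and each of these zero sets lies in countably many hypersurfaces of $\mathsf S$. ∎

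In particular, for almost every $k$ the projections $P(\beta)$ above $k$ sum to the identity.

*Proof of Theorem 1.* The points where the vector field is tangent to $\mathbb R^d\times\mathcal W$ form a closed set, so $\Omega_T$ is open. Initial points of orbits with a tangency are critical values of the map $(t,z)\mapsto\Phi_{-t}z$, where $z\in\mathbb R^d\times\mathcal W$. By Sard's theorem they form a null set.

It remains to treat orbits that cease to exist. Fix a compact $K\subset X$. By (2) and (7), $|\nabla E|^2\le4E+C$. Since $E+U$ is conserved, orbits from $K$ satisfy $|\dot q|\le C(1+|q|)$. So, as long as they exist in $[0,T]$, the quantities $q,k,E$ and their time derivatives are bounded by a constant $L$.

Let $K'\subset K$ consist of the points with lifespan $t_*\le T$. Along such an orbit $(q,k,E)$ converges as $t\uparrow t_*$. If the limit of $(k,E)$ were tame, the orbit would eventually stay on one sheet above it, and could be continued. Hence $k(t_*)\in Z$. If $d=1$, this shows that $K'$ is empty.

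For $d\ge2$, use Lemma 6 to cover $Z$ by balls with centres $k_i$ and radii $r_i<\delta$, where $\sum r_i^{d-1}<\delta$. Take $\delta/L$ smaller than the minimal lifespan on $K$. For some $i$, each orbit from $K'$ then spends time at least $r_i/L$ in
$$
X_i=\{z:|q|\le L,\ E\le L,\ |k-k_i|\le2r_i\}.
$$
The number of eigenvalues below $L$ is bounded, so $|X_i|\le Cr_i^d$. Since the flow preserves volume,
$$
|K'|\le\sum_i\frac L{r_i}\int_0^T\big|\{z\in K:t<t_*(z),\ \Phi_tz\in X_i\}\big|\,dt\le CLT\sum_ir_i^{d-1}.
$$
Letting $\delta\to0$ gives $|K'|=0$. ∎

## 4. Almost orthogonality

By Sobolev's inequality in $\xi$, the function $\sup_\xi\langle\xi\rangle^d|\phi(\xi,\cdot)|$ has $\mathcal H$-norm bounded by a seminorm of $\phi\in\mathcal S$. Hence $W_{q,k}:\mathcal S\to L^2$ is well defined and continuous.

Expanding $\overline{\phi'}\phi$ in a Fourier series in $y$ gives
$$
\langle W_{q',k'}\phi',W_{q,k}\phi\rangle=\sum_{\gamma\in\Gamma^*}\vartheta_\gamma\int e^{i(p+\gamma-p')\cdot\xi/\sqrt\varepsilon}\Big\langle\phi'\Big(\xi+\frac{q-q'}{\sqrt\varepsilon}\Big),e^{-i\gamma\cdot y}\phi(\xi)\Big\rangle_{\mathcal H}d\xi, \tag{10}
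$$
with $|\vartheta_\gamma|=1$. Integrate by parts and use that $A$ is Lipschitz. For every $N$, the term with index $\gamma$ is at most a product of seminorms of $\phi$ and $\phi'$ times $\omega_\gamma^{-N}$, where
$$
\omega_\gamma=1+\varepsilon^{-1/2}\,|(q-q',\,k+\gamma-k')|.
$$
This bound also justifies (10), by approximation with trigonometric polynomials in $y$.

**Lemma 7.** *Let $z\mapsto(q_z,k_z,\phi_z)$ be a measurable family on a measure space with measure $\nu$. Suppose that $k_z$ is bounded and $\phi_z$ is bounded in $\mathcal S$. Suppose also that the image of $\nu$ under $z\mapsto(q_z,k_z)$ gives bounded mass to every ball of radius $\sqrt\varepsilon$. Then*
$$
\Big\|\int c(z)W_{q_z,k_z}\phi_z\,d\nu\Big\|_{L^2}\le C\|c\|_{L^2(\nu)},
$$
*where $C$ depends only on these bounds.*

*Proof.* The $\Gamma^*$-periodization of the image measure also gives bounded mass to such balls. Hence $\sup_{z'}\int\sum_\gamma\omega_\gamma^{-N}d\nu(z)\le C$ for $N>2d$. Expand the squared norm, and apply (10) and Schur's test. ∎

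## 5. Proof of Theorem 2

Put $\tau=\varepsilon^{1/(m+1)}\ge\sqrt\varepsilon$ and normalize $\|c\|_{L^2(\nu)}=1$.

It suffices to prove (4) when $K$ is a small neighbourhood of one point $z_0$ and $T=\delta$ is small. To see this, cover the compact set $\bigcup_{t\le T}\Phi_tK$ by finitely many such neighbourhoods, and divide $[0,T]$ into sufficiently short steps. At each step split the superposition among the neighbourhoods. Beam evolution composes in time and keeps profiles bounded. It keeps measures admissible up to a constant, because $\Phi_t$ is locally bi-Lipschitz. The errors add because $\mathcal U$ is unitary.

We therefore work in one tame neighbourhood, centred below $z_0$, with $z_0$ on the sheet $(E,P)=(E_1,P_1)$. Until Step 5, $z_0$ is not a point of tangency.

For profiles, $O(r)$ means that each seminorm of $\mathcal S$ is at most $Cr$, uniformly in $z,t,\varepsilon$. The profiles in our ansatz satisfy the same bounds in $\mathcal S(\mathbb R^d;\mathcal D)$, so their packets lie in the domain of $H^\varepsilon$.

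### Step 1. Expansion along an orbit

Taylor expansion of $A$ and $U$, together with (1), gives
$$
(i\varepsilon\partial_t-H^\varepsilon)\,e^{iS/\varepsilon}W_{q,k}\varphi=e^{iS/\varepsilon}W_{q,k}\mathcal L\varphi,
$$
$$
\mathcal L=(E-H)+\sqrt\varepsilon\,(\nabla E-v)\cdot\eta+\varepsilon\big(i\partial_t-\tfrac12\eta^2+A_2\cdot v-U_2\big)+\varepsilon^{3/2}R^\varepsilon.
$$
Here $H=H(k(t))$, and $R^\varepsilon:\mathcal S(\mathbb R^d;\mathcal D)\to\mathcal S$ is uniformly bounded.

Let $\Theta_j=1+\sqrt\varepsilon\,\eta\cdot\nabla P_j$. If $\varphi=P_j\varphi$, then (7) on sheet $j$ gives
$$
(E-H)\Theta_j\varphi+\sqrt\varepsilon\,(\nabla E-v)\cdot\eta\,\varphi=(E-E_j)\Theta_j\varphi+\sqrt\varepsilon\,\eta\cdot\nabla(E-E_j)\,\varphi. \tag{11}
$$
Take $j=1$, and let $\phi$ solve (3). Then $\mathcal L\Theta_1\phi=\varepsilon h+O(\varepsilon^{3/2})$, where
$$
h=\sum_{l,n}(\partial_lE-v_l)(\partial_nP)\eta_l\eta_n\phi+\big(i\partial_t-\tfrac12\eta^2+A_2\cdot v-U_2\big)\phi. \tag{12}
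$$
Both $h$ and $\partial_th$ are $O(1)$.

We claim that $Ph=0$. Put $T_{ln}=P(\partial_lE-v_l)(\partial_nP)P$. By (7) and (8),
$$
T_{ln}=P(\partial_lP)(H-E)(\partial_nP)P,\qquad T_{ln}+T_{nl}=(\delta_{ln}-\partial_l\partial_nE)P.
$$
Since $[\eta_l,\eta_n]=iB_{ln}$, it follows that
$$
\sum T_{ln}\eta_l\eta_n=\tfrac12\sum(\delta_{ln}-\partial_l\partial_nE)\eta_l\eta_nP+\mathcal M .
$$
Hence $Ph=iP\partial_t\phi-(Q-\mathcal M)\phi$. This vanishes by (3), because $P[\dot P,P]P=0$.

Let $\Pi^\perp=1-\sum_jP_j$. The operator $(H-E)^{-1}\Pi^\perp:\mathcal H\to\mathcal D$ is smooth in $k$. So the profile $\varphi_\perp=\varepsilon(H-E)^{-1}\Pi^\perp h$ is $O(\varepsilon)$ and satisfies
$$
\mathcal L(\Theta_1\phi+\varphi_\perp)=\varepsilon\sum_{j\ge2}P_jh+O(\varepsilon^{3/2}). \tag{13}
$$
If $J=1$, Duhamel's formula and Lemma 7 finish the proof, with error $O(\sqrt\varepsilon)$. From now on $J\ge2$, so $z_0$ lies on the wall.

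### Step 2. Correctors at the wall

Fix $j\ge2$. Write $n=m_{1j}$, $\mathcal E=E-E_j$ and $\sigma=\sigma(k(t))$. Define
$$
\tau_j=\varepsilon^{1/(n+1)},\qquad \ell=|\sigma|+\tau_j,\qquad \kappa=\frac{\mathcal E}{\mathcal E^2+\tau_j^{2n}},\qquad b=\sqrt\varepsilon\,\kappa\,\eta\cdot\nabla\mathcal E.
$$
We have $\sqrt\varepsilon\le\tau_j\le\tau$. Since $\mathcal E$ is $\sigma^n$ times a nonvanishing function,
$$
\kappa=O(\ell^{-n}),\quad \dot\kappa=O(\ell^{-n-1}),\quad 1-\kappa\mathcal E=O\big((\tau_j/\ell)^2\big),\quad b=O(\tau_j/\ell),\quad \dot b=O(\ell^{-1}).
$$
The last two bounds are for operators on $\mathcal S$.

Set $\varphi_j=-\varepsilon\kappa(1-b)P_jh$. Then $\varphi_j=O(\tau)$, $\mathcal E\varphi_j=O(\varepsilon)$ and $\partial_t\varphi_j=O(1)$. So (11) yields
$$
\mathcal L\Theta_j\varphi_j=\big(\mathcal E+\sqrt\varepsilon\,\eta\cdot\nabla\mathcal E+i\varepsilon\partial_t\big)\varphi_j+O(\varepsilon\tau).
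$$
The term in which $\partial_t$ falls on $P_jh$ is also $O(\varepsilon\tau)$. Using
$$
1-(\kappa\mathcal E+b)(1-b)=(1-\kappa\mathcal E)(1-b)+b^2,
$$
we obtain $\mathcal L\Theta_j\varphi_j+\varepsilon P_jh=\varepsilon r_j+O(\varepsilon\tau)$, where
$$
r_j=\Big[(1-\kappa\mathcal E)(1-b)+b^2-i\varepsilon\tfrac{d}{dt}\big(\kappa(1-b)\big)\Big]P_jh. \tag{14}
$$
The bracket acts only in $\xi$, so $r_j=P_jr_j$. Since $\varepsilon\ell^{-n-1}=(\tau_j/\ell)^{n+1}$, the bracket is $O(w(\sigma))$, where
$$
w(s)=(1+|s|/\tau)^{-2}.
$$

The profile $\Theta_1\phi+\varphi_\perp+\sum_{j\ge2}\Theta_j\varphi_j$ differs from $\phi$ by $O(\tau)$. Apply Duhamel's formula to its superposition. With (13) and Lemma 7 we get
$$
\Psi(t)-\mathcal U(t)\Psi(0)=-i\sum_{j\ge2}\int_0^t\mathcal U(t-s)F_j(s)\,ds+O_{L^2}(\tau), \tag{15}
$$
where $F_j(s)=\int c\,e^{iS(s)/\varepsilon}W_{q(s),k(s)}r_j(s)\,d\nu$.

### Step 3. A first bound

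By transversality, the orbit of each $z$ near $z_0$ meets the wall at a unique small time $\theta(z)$, possibly negative. The function $\theta$ is smooth, $\theta(z_0)=0$, and $|\sigma(k(s))|\ge C^{-1}|s-\theta(z)|$. Thus $r_j(s)=O(w(s-\theta(z)))$.

Put $N(s)=\|c\,w(s-\theta)\|_{L^2(\nu)}$. Lemma 7 gives $\|F_j(s)\|\le CN(s)$. By Cauchy–Schwarz and Fubini,
$$
\int_0^\delta N(s)\,ds\le\sqrt\delta\,\|w\|_{L^2(\mathbb R)}\le C\sqrt\tau. \tag{16}
$$
This proves (4) with $\sqrt\tau$ in place of $\tau$.

### Step 4. The full rate

The loss in Step 3 arises because different beams cross at different times. We remove it by showing that the packets they emit remain almost orthogonal.

Let $Y_j$ and $\Phi^j$ be the vector field and flow of sheet $j$, in the common coordinates $(q,k)$. On the wall, $\nabla(E_1-E_j)$ is a multiple of $\nabla\sigma$. Since $B$ is antisymmetric,
$$
d\sigma(Y_1-Y_j)=\nabla\sigma\cdot B\nabla(E_1-E_j)=0\quad\text{on the wall}. \tag{17}
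$$
So every $Y_j$ is transversal to the wall at $z_0$, and Step 3 applies on every sheet.

The function $F_j(s)$ is a superposition on sheet $j$, with coefficients $c\,w(s-\theta)$ and bounded profiles. After shrinking $K$ and $\delta$, Step 3 lets us replace $\mathcal U(t-s)F_j(s)$ by its beam evolution, with error $C\sqrt\tau N(s)$. By (16), the total error in (15) is $O(\tau)$.

What remains is
$$
\int_0^t\!\!\int c(z)\,w(s-\theta(z))\,W_{\Phi^j_{t-s}\Phi^1_sz}\,\tilde r(t,s,z)\,d\nu(z)\,ds,\qquad \tilde r=O(1). \tag{18}
$$
Substitute $s=s'+\theta(z)$, and absorb the restriction $0\le s\le t$ into $\tilde r$. For fixed $t$ and $s'$, the packets are centred at
$$
\Xi_{t,s'}(z)=\Phi^j_{t-s'-\theta(z)}\Phi^1_{s'+\theta(z)}z .
$$
At $(t,s',z)=(0,0,z_0)$, its differential in $z$ is $\mathrm{Id}+(Y_1-Y_j)\otimes d\theta$. There $d\theta$ is a multiple of $d\sigma$, so this differential has determinant one by (17).

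After shrinking $K$ and $\delta$ again, the maps $\Xi_{t,s'}$ are therefore uniformly bi-Lipschitz on $K$. Apply Lemma 7 for each $s'$. It bounds the norm of (18) by $C\int w(s')\,ds'\le C\tau$. This proves (4).

### Step 5. Dimension one

Let $d=1$, and allow $z_0$ to be a point of tangency. Steps 1 and 2 did not use transversality. For $j\ge2$, formula (12) gives
$$
P_jh=P_j(E'-v)P'\eta^2\phi+A_2P_jv\phi+i\dot k\,P_jP'\phi .
$$
By (8) and (7),
$$
2P_j(E'-v)P'=(E_j-E)P_jP'',\qquad P_jvP=(E-E_j)P_jP'.
$$
Also $|\dot k|\le C|\dot\sigma|$. Hence $P_jh=O(|\sigma|+|\dot\sigma|)$, and (14) gives $r_j=O(\tau+|\dot\sigma|w(\sigma))$.

Let $\tilde w(s)=\int_0^sw^2$, so that $|\tilde w|\le\tau$. Integration by parts gives
$$
\int_0^\delta\dot\sigma^2w(\sigma)^2\,dt=\int_0^\delta\dot\sigma\,\frac d{dt}\tilde w(\sigma)\,dt=O(\tau).
$$
As in Step 3, it follows that $\int_0^\delta\|F_j(s)\|\,ds\le C\sqrt\tau$. ∎

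## 6. Proofs of Theorems 3 and 4

For $\gamma\in\Gamma^*$, the function $\mathsf W_{q,k}e^{i\gamma\cdot y}$ is, up to a phase, the standard coherent state at $(q,k+\gamma+A(q))$. The standard resolution of the identity therefore gives
$$
(2\pi\varepsilon)^{-d}\int_{\mathbb R^d\times Y^*}\mathsf W_{q,k}\mathsf W_{q,k}^*\,dq\,dk=1.
$$
By Lemma 6, the map $\mathcal C:\psi\mapsto c_\psi$ is thus an isometry into the space of $\nu_\varepsilon$-square-integrable sections of $\operatorname{Ran}P$ over $\bar X$. Its adjoint is $\mathcal C^*c=\int\mathsf W_{q,k}c(z)\,d\nu_\varepsilon$.

### Proof of Theorem 3

(a) Write $\psi=\mathcal C^*\mathbf 1_Kc_\psi+\mathcal C^*\mathbf 1_{\bar X\setminus K}c_\psi$. Apply Theorem 2 to the first term, and $\|\mathcal C^*\|\le1$ to the second.

(b) Changing $S_0$ away from the support of $a$, we may assume that its third derivatives are bounded. For an $\mathcal H$-valued function $u$ supported in $\operatorname{supp}a$, put
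$$
\mathcal Iu=(4\pi\varepsilon)^{-d/4}\int e^{iS_0(q)/\varepsilon}\,W_{q,k_0(q)}\big(g_{\nabla^2S_0(q)}\otimes u(q)\big)\,dq.
$$
Lemma 7, with $d\nu=\varepsilon^{-d/2}dq$, gives $\|\mathcal Iu\|\le C_0\|u\|_{L^2(\mathbb R^d\times\mathbb T)}$. Moreover $\Psi_K(0)=\mathcal Ia_K$.

Let $T_q$ be the quadratic Taylor polynomial of $S_0$ at $q$. Then
$$
(\mathcal Ia-\psi_0)(x)=(2\pi\varepsilon)^{-d/2}\int\Big[a\big(q,\tfrac x\varepsilon\big)e^{iT_q(x)/\varepsilon}-a\big(x,\tfrac x\varepsilon\big)e^{iS_0(x)/\varepsilon}\Big]e^{-|x-q|^2/2\varepsilon}\,dq.
$$
The function $a^*(y)=\sup_x(|a|+|\nabla_xa|)(x,y)$ belongs to $\mathcal H$ by Sobolev's inequality. The bracket vanishes unless $x$ or $q$ lies in $\operatorname{supp}a$, and it is at most
$$
Ca^*(x/\varepsilon)\big(|x-q|+|x-q|^3/\varepsilon\big).
$$
Hence $|\mathcal Ia-\psi_0|\le C\sqrt\varepsilon\,\langle x\rangle^{-d}a^*(x/\varepsilon)$. Summing over lattice cells gives $\|\mathcal Ia-\psi_0\|\le C\sqrt\varepsilon$. Therefore
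$$
\|\psi_0-\Psi_K(0)\|\le C\sqrt\varepsilon+C_0\|a-a_K\|.
$$
Theorem 2, with $\nu$ a constant multiple of $\varepsilon^{-d/2}dx$ on $K$, completes the proof of (b).

(c) If $S_0$ is regular, then $a_K\to a$ in $L^2$ along a compact exhaustion of $\Lambda\cap\Omega_T$, by dominated convergence. Let $K_\varepsilon$ run through this exhaustion slowly enough.

By Lemma 6 and Theorem 1, almost every $(q,k)$ has $k\notin Z$ and has all points of $X$ above it in $\bigcap_T\Omega_T$. The map $(x,\zeta)\mapsto(x,k_0(x)+\zeta)$ preserves measure. Fubini's theorem now gives regularity for almost every $\zeta$.

If all bands are separated, then $Z$ and $\mathcal W$ are empty and $\Omega_T=X$. If $d=1$, then $Z$ is empty and we use the last assertion of Theorem 2. ∎

### Proof of Theorem 4

(a) Fix $t$ and an open set $\mathcal O\subset\bar X$, also viewed as a $\Gamma^*$-invariant subset of $X$. Let $K\subset\bar X$ be open, with compact closure in $\Omega_T\cap\Phi_t^{-1}\mathcal O$. Put $\mathcal Gc=\int_KG_z(t)(g_0\otimes c(z))\,d\nu_\varepsilon$. We first show that
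$$
\|\mathbf 1_{\bar X\setminus\mathcal O}\,\mathcal C\mathcal G\|\le C\sqrt\varepsilon. \tag{19}
$$

Let $\Pi(q',k')$ be the sum of the $P(\beta')$ over those $\beta'$ above $k'$ with $(q',\beta')\notin\mathcal O$. For $(q,\beta)\in\Phi_tK$ and a unit vector $u\in\operatorname{Ran}P(\beta)$, we claim that
$$
\|\Pi(q',k')e^{-i\gamma\cdot y}u\|\le C\,|(q-q',\,k+\gamma-k')|.
$$
This needs proof only when the right side is small. In that case, consider the sheet through the $\gamma$-translate of $(q,\beta)$. Its point above $(q',k')$ lies in $\mathcal O$, so the projection at that point is orthogonal to $\Pi(q',k')$. The claim follows because $P$ is Lipschitz on the sheet.

Inserting this bound in (10) gives
$$
\|\Pi(q',k')\mathsf W_{q',k'}^*G_z(t)(g_0\otimes u_0)\|\le C_N\sqrt\varepsilon\,\|u_0\|\sum_\gamma\omega_\gamma^{1-N}.
$$
Schur's test proves (19).

Now let $\|\psi\|=1$, $c=\mathcal C\psi$ and $c_t=\mathcal C\mathcal U(t)\psi$. By Theorem 2, $\mathcal Gc=\mathcal U(t)\mathcal C^*\mathbf 1_Kc+o(1)$, uniformly in $\psi$. Together with (19), this gives
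$$
\|\mathbf 1_Kc\|^2=\langle\mathcal C\mathcal Gc,c_t\rangle+o(1)\le\|\mathbf 1_Kc\|\,\|\mathbf 1_{\mathcal O}c_t\|+o(1).
$$
Thus $\mu^\varepsilon_\psi(K)\le\mu^\varepsilon_{\mathcal U(t)\psi}(\mathcal O)+o(1)$.

Average this inequality over the spectral decomposition of $\varrho^\varepsilon$, let $\varepsilon\to0$, and let $K$ exhaust $\Omega_T\cap\Phi_t^{-1}\mathcal O$. We obtain
$$
\liminf_{\varepsilon\to0}\int_{\mathcal O}f^\varepsilon(t)\,dz\ge\big((\Phi_t)_*\mu_0\big)(\mathcal O).
$$
The portmanteau theorem gives (a).

(b) By (10), $\|\mathsf W_{q,k}\|\le C$. So (F) gives $0\le F^\varepsilon\le C$ and $f^\varepsilon\le C\operatorname{rank}P$. By (2), for almost every $k$,
$$
\sum_{\beta\text{ above }k}E\,f^\varepsilon\le\sum_\gamma\big(|k+\gamma|^2+C\big)\langle e^{i\gamma\cdot y},F^\varepsilon e^{i\gamma\cdot y}\rangle .
$$
The matrix elements on the right are values of the ordinary Husimi function of $\varrho^\varepsilon$, whose second moments are bounded by (F). Hence $\int(|q|^2+E)f^\varepsilon\,dz\le C$.

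The function $E$ is bounded below. Each set $\{|q|^2+E\le R\}\subset\bar X$ has finite measure, and $\operatorname{rank}P$ is bounded on it. The Dunford–Pettis theorem now gives weak compactness in $L^1$. Every limit is absolutely continuous, so it is concentrated on $\Omega_T$ by Theorem 1. ∎

## 7. Proof of Theorem 5

The self-consistent potential is too rough for beams, so we pass to the limit in the weak formulation. It suffices to work on $[0,T]$ and then take a diagonal subsequence.

### Step 1. Compactness

The Lieb–Thirring inequality [LT] states that
$$
\int\varrho(x,x)^{5/3}dx\le C\|\varrho\|^{2/3}\operatorname{tr}(-\Delta\varrho).
$$
So (F) bounds $n^\varepsilon(0)$ in $L^1\cap L^{5/3}\subset\dot H^{-1}$. By scaling, $|V(x/\varepsilon)|\le-\frac{\varepsilon^2}4\Delta+C$ as quadratic forms. Hence the initial energy is bounded, and its conservation bounds the kinetic energy at all times.

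The continuity equation $\partial_tn^\varepsilon+\operatorname{div}j^\varepsilon=0$ holds with $\int|j^\varepsilon|^2/n^\varepsilon\le C$. This bounds the second moment of $n^\varepsilon$, so (F) holds uniformly on $[0,T]$. It also makes $n^\varepsilon$ equicontinuous in time with values in distributions.

Probability densities with bounded $L^{5/3}$ norm and bounded second moment form a relatively compact set in $\dot H^{-1}$. Indeed, their tails are small in $L^{6/5}$, and Rellich's theorem applies on balls. By Arzelà–Ascoli, along a subsequence,
$$
n^\varepsilon\to n\ \text{ in }C([0,T];\dot H^{-1}),\qquad \nabla U^\varepsilon\to\nabla U\ \text{ in }C([0,T];L^2).
$$
Also $U^\varepsilon$ is bounded, since $5/3>3/2$.

We have $0\le F^\varepsilon\le C$ and $\int_{\mathbb R^3\times Y^*}\operatorname{tr}F^\varepsilon=1$. So we may assume that $F^\varepsilon\rightharpoonup F$ weakly in $L^2_{t,q,k}$ with Hilbert–Schmidt values, locally in $k$.

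### Step 2. Test operators

Put $\|\mathsf T\|_\varepsilon=\varepsilon^{3/2}\|\mathsf T\|_{\rm HS}$. By (F), $|\operatorname{tr}(\varrho^\varepsilon\mathsf T)|\le C\|\mathsf T\|_\varepsilon$.

Let $b(k)$ be a smooth, compactly supported family of Hilbert–Schmidt operators on $\mathcal H$, with kernels $b(k;y,y')$. Define $\widehat b$ by the kernel
$$
\widehat b(x,x')=(2\pi\varepsilon)^{-3}\int e^{ik\cdot\zeta}\,b\big(k;\tfrac x\varepsilon,\tfrac{x'}\varepsilon\big)\,dk,\qquad\zeta=\frac{x-x'}\varepsilon.
$$
Integration by parts in $k$ gives, for every $N$,
$$
|\widehat b(x,x')|\le\varepsilon^{-3}\langle\zeta\rangle^{-N}h_N(x/\varepsilon,x'/\varepsilon),\qquad h_N\in L^2(\mathbb T^2). \tag{20}
$$
Summing over pairs of lattice cells yields the following rule.

> **(R)** If $|\mathsf w(x,x')|\le\delta\langle x\rangle^{-2}\langle\zeta\rangle^4$, then the operator with kernel $\mathsf w\,\widehat b$ has norm $\|\cdot\|_\varepsilon\le C_b\delta$.

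Let $a\in C_c^\infty(\mathbb R^3)$. The operator $(2\pi\varepsilon)^{-3}\int a(q)\mathsf W_{q,k}b(k)\mathsf W_{q,k}^*\,dq\,dk$ has kernel
$$
a_\varepsilon\big(\tfrac{x+x'}2\big)\,e^{-\varepsilon|\zeta|^2/4}\,\widehat b(x,x'),\qquad a_\varepsilon=a*(\pi\varepsilon)^{-3/2}e^{-|\cdot|^2/\varepsilon}.
$$
By (R), it differs from $a\widehat b$ by $O(\varepsilon)$ in $\|\cdot\|_\varepsilon$. Hence
$$
\operatorname{tr}(\varrho^\varepsilon a\widehat b)=\int a\operatorname{tr}(F^\varepsilon b)\,dq\,dk+O(\varepsilon). \tag{21}
$$

Now let $b$ be a finite sum of terms $|u(k)\rangle\langle u'(k)|$ with $u,u'\in C_c^\infty(\mathbb R^3;\mathcal D)$. We have $[H_{\rm per},\widehat b]=\widehat{[H,b]}$ and $\varepsilon D\,\widehat b=\widehat{vb}$. So (5) gives
$$
\frac d{dt}\operatorname{tr}(\varrho^\varepsilon a\widehat b)=\operatorname{tr}\varrho^\varepsilon\Big(\frac i\varepsilon a\widehat{[H,b]}+\nabla a\cdot\widehat{vb}-\frac{i\varepsilon}2(\Delta a)\widehat b+\frac i\varepsilon a[U^\varepsilon,\widehat b]\Big). \tag{22}
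$$

In dimension three, $\mathcal D\subset L^\infty$. For these $b$, the functions $h_N$ in (20) are therefore bounded. Since $\|\varphi-\varphi(\cdot-\varepsilon\zeta)\|_2\le\varepsilon|\zeta|\,\|\nabla\varphi\|_2$, we get
$$
\|\varepsilon^{-1}[\varphi,\widehat b]\|_\varepsilon\le C_b\|\nabla\varphi\|_2\qquad(\varphi\in\dot H^1). \tag{23}
$$
For $\varphi\in C_c^\infty$, Taylor's formula and (R) give
$$
\tfrac i\varepsilon a[\varphi,\widehat b]=-a\nabla\varphi\cdot\widehat{\nabla_kb}+O(\varepsilon)\quad\text{in }\|\cdot\|_\varepsilon.
$$
Approximate $U$ in $C([0,T];\dot H^1)$ by smooth compactly supported functions, and use (21) and (23). It follows that the last term of (22) is uniformly bounded, and that it converges weakly in $t$ to
$$
-\int a\,\nabla U\cdot\operatorname{tr}(F\nabla_kb)\,dq\,dk. \tag{24}
$$

### Step 3. The interband terms vanish

Multiply (22) by $\varepsilon$ and pass to the limit in distributions in $t$. We may replace $b$ by $\chi(k)b$ with any cutoff $\chi$, so
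$$
\operatorname{tr}(F[H,b])=0\quad\text{almost everywhere}. \tag{25}
$$

We apply (25) twice, locally on a sheet. First, (7) gives $(\nabla E-v)P=[H,(\nabla P)P]$. Second, away from the wall the reduced resolvent $R=(H-E)^{-1}(1-P)$ is smooth, and
$$
\nabla P=\big[H,\ R(\nabla P)P-P(\nabla P)R\big].
$$
After localization in $k$, both operators commuted with $H$ here have the finite-rank form required in Step 2.

The wall has measure zero, and $F$ is an $L^2$ function. With $f=\operatorname{tr}(FP)$, we conclude that almost everywhere on the whole sheet,
$$
\operatorname{tr}(FvP)=f\,\nabla E,\qquad\operatorname{tr}(F\nabla P)=0. \tag{26}
$$

### Step 4. The limit equation

Take $b=\chi(k)P(k)$, where $\chi$ is supported in a sheet. Its support may meet the wall, since $P$ is smooth there. Now $[H,b]=0$, so (21), (22), (24) and (26) give
$$
\frac d{dt}\int a\chi f\,dz=\int\big(\chi\,\nabla a\cdot\nabla E-a\,\nabla U\cdot\nabla\chi\big)f\,dz .
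$$
This is the transport equation in (6), for compactly supported test functions.

For this $b$ the right side of (22) is uniformly bounded. Hence $\int a\chi f^\varepsilon(t)\,dz$ converges uniformly in $t$. The proof of Theorem 4(b) gives weak $L^1$ compactness at each time, so $f^\varepsilon(t)\rightharpoonup f(t)$ in $L^1(\bar X)$ for every $t$. Taking $q$-marginals gives $n=\int_{\mathcal B/\Gamma^*}f\,dk$, which proves the Poisson equation.

It remains to admit the larger class of test functions. Let $\varphi$ be one, vanishing for $E\ge E_0$. The non-tame points with energy at most $E_0$ project to a compact subset of $\mathbb R^3/\Gamma^*$. By Lemma 6, this set is covered by finitely many balls with $\sum r_i^2<\delta$.

Multiplying standard cutoffs for these balls gives a smooth $\chi_\delta(k)$ that vanishes near the set and satisfies
$$
\|1-\chi_\delta\|_{L^1}+\|\nabla\chi_\delta\|_{L^1}\le C\delta.
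$$
The function $\chi_\delta\varphi$ has compact support, so it is an allowed test function. On the support of $\varphi$, both $f$ and the number of sheets are bounded, and $\nabla U$ is integrable in $(t,q)$. The term containing $\nabla\chi_\delta$ is therefore $O(\delta)$. Letting $\delta\to0$ completes the proof. ∎
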